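\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
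\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\MEM}{\mathsf{MEM}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\title{The Hain--Matsumoto relations are complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Hain and Matsumoto that the real regulator is injective on $\Ext^2$ of universal mixed elliptic motives, by interpreting the coproduct in Steinberg homology as a constant term. It follows that the known relations in the fundamental Lie algebra of this category generate all relations. We also show that every universal mixed elliptic motive comes from a Nori motive.
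\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The category of mixed Tate motives over $\Z$ is governed by a free Lie algebra, because its groups $\Ext^2$ vanish \cite{DG}. Its counterpart in genus one is the category $\MEM$ of \emph{universal mixed elliptic motives} of Hain--Matsumoto \cite{HM}. Let $\HH$ be the first cohomology of the universal elliptic curve $E\to\cM_{1,1}$. An object of $\MEM$ is a compatible system of Betti, de Rham, Hodge, and $\ell$-adic local systems on $\cM_{1,1}$ whose weight-graded pieces are sums of the $S^m\HH(r)$, and whose fibre at the tangent vector $\partial/\partial q$ at the cusp is a mixed Tate motive over $\Z$. The tannakian group of $\MEM$ is an extension of $\GL_2$ by a prounipotent group, and we write $\fu$ for the Lie algebra of the latter.

The generators of $\fu$ correspond to Eisenstein series and odd zeta values. Its relations are counted by the groups $\Ext^2_\MEM(\Q,S^m\HH(r))$, and two families of them are known. Pollack \cite{Pollack} found quadratic relations attached to cusp forms in a quotient of $\fu$. Using computations of Brown \cite{Brown}, Hain and Matsumoto lifted these to $\fu$, and found \emph{arithmetic relations} describing the action of the zeta generators. They conjectured that there are no others, or more precisely that the regulator to real Deligne cohomology
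\[\mathrm{reg}\colon\Ext^2_\MEM(\Q,S^m\HH(r))\otimes\R\longrightarrow H^2_\cD(\cM_{1,1/\R};S^m\HH(r))\]
is injective \cite[Section 17]{HM}. This is the analogue for $\MEM$ of the injectivity in Beilinson's conjectures. Our main result proves it. We write $S_k$ for the space of cusp forms of weight $k$ for $\SL_2(\Z)$.

\begin{atheorem}\label{athm:main}
The map $\mathrm{reg}$ is injective for all $m\geq0$ and $r\in\Z$, and
\[\dim\Ext^2_\MEM(\Q,S^m\HH(r))=\begin{cases}\dim S_{m+2}+1&\text{if $m>0$ and $r\geq m+4$ are both even,}\\ \dim S_{m+2}&\text{for all other $r\geq m+2$,}\\0&\text{if $r<m+2$.}\end{cases}\]
\end{atheorem}

\begin{remark*}
The lower bound is due to Brown and Hain--Matsumoto; the upper bound is new. The map $\mathrm{reg}$ is bijective unless $m>0$ is even and $r=m+2$. In that case it misses one dimension, because $\Z^\times$ is finite.
\end{remark*}

\begin{acorollary}\label{acor}
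The lifts of Pollack's relations and the arithmetic relations form a minimal set of defining relations for $\fu$.
\end{acorollary}

To bound the number of relations one has to construct motives. We do so using complements of arrangements in powers of $E$, whose cohomology is described by Steinberg modules. The obstructions then lie in homology groups of $\GL_n(\Q)$, and we need these to vanish for $n\geq3$. Here we use the idea with which Kupers--Miller--Patzt \cite{KMP} detected the Morita classes: under Bieri--Eckmann duality, the coproduct in Steinberg homology of Ash--Miller--Patzt \cite{AMP} becomes restriction to a parabolic subgroup followed by fibre integration. Adelically this is a constant term of automorphic forms, so Franke's work \cite{Franke} controls its kernel and cokernel.

The construction also shows that the objects of $\MEM$, which are defined only through their realisations, are of geometric origin.

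\begin{atheorem}\label{athm:nori}
Every universal mixed elliptic motive is the realisation of a Nori motivic local system on $\cM_{1,1/\Q}$.
\end{atheorem}

\begin{remark*}
The link between motivic Lie algebras and the cohomology of general linear groups is due to Goncharov \cite{Goncharov}; see Charlton--Radchenko--Rudenko \cite{CRR} and Kupers--Rudenko--Sierra \cite{KRS} for recent results in the mixed Tate case. Our use of arrangements builds on the elliptic polylogarithm of Beilinson--Levin \cite{BL} and on the Eisenstein cocycles of Bergeron--Charollois--Garc\'ia \cite{BCG} and Sharifi--Venkatesh \cite{SV}. Deng \cite{Deng} used Franke's work and constant terms to prove the Church--Farb--Putman conjecture.
\end{remark*}

\begin{notation*}
In Sections \ref{sec:coproduct} and \ref{sec:generic} we take complex coefficients. We write $G=\GL_n$, $G_p=G(\Q_p)$, $G_f=G(\A_f)=G_2\times G'$, and $V=(\Q^n)^\vee$. For $\lambda=(a,b)$ with $a\geq b\geq0$, we write $V_\lambda$ for the Schur functor. Parabolic induction and Jacquet modules are normalised, and homology of $p$-adic groups is smooth homology.
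\end{notation*}

\section{The coproduct as a constant term}\label{sec:coproduct}

In this section, we extend the geometric description of the coproduct to the adelic setting, and find a summand on which the coproduct is invertible.

\subsection{Bieri--Eckmann duality}
The Steinberg module $\St(V)$ is generated by apartment classes $[v_1,\dots,v_n]$. These are alternating, depend only on the lines $\Q v_i$, vanish for dependent vectors, and satisfy
\begin{equation}\label{eq:rel}
\textstyle\sum_{i=0}^n(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_n]=0.
\end{equation}
By the Orlik--Solomon theorem \cite[Chapter 3]{OT}, the span of the apartment classes formed from any given set of lines is presented by those of these relations which involve only lines in the set. For a subspace $V_0\subseteq V$ of dimension $j$, the coproduct has a component
\[\Delta_{V_0}\colon\St(V)\longrightarrow\St(V_0)\otimes\St(V/V_0).\]
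It sends $[v_1,\dots,v_n]$ to $[v_1,\dots,v_j]\otimes[v_{j+1},\dots,v_n]$ if $v_1,\dots,v_j$ span $V_0$, and to zero if no subset of the $v_i$ spans $V_0$.

Let $P=LN$ be the stabiliser of $\Q^d\subset\Q^n$, so that $L=\GL_d\times\GL_{n-d}$. Let $\delta$ be its modulus character and $V_0$ the annihilator of $\Q^d$. Consider the smooth $G_f$-module
\[\bH_*(n,\lambda)\coloneqq H_*(G(\Q);\St(V)\otimes V_\lambda\otimes C_c^\infty(G_f)).\]
If $\lambda$ has at most $d$ parts, then $(V_\lambda)_N=(V/V_0)_\lambda$. The coproduct, Shapiro's lemma, and the projection $P\to L$ then give a map
\[\Delta_d\colon\bH_*(n,\lambda)\longrightarrow\Ind_{P_f}^{G_f}\big(\delta^{1/2}\otimes\bH_*(d,\lambda)\boxtimes\bH_*(n-d,0)\big).\]
Let $X$ be the symmetric space of $G$, let $o$ be its orientation character, and put $Y=G(\Q)\backslash(X\times G_f)$. At level one and for $\lambda=0$, the following is the argument of \cite[Theorem 3.5]{KMP}.

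\begin{proposition}\label{prop:geometric}
Bieri--Eckmann duality identifies $\bH_j(n,\lambda)$ with $H^{\binom n2-j}(Y;V_\lambda\otimes o)$. Up to sign, it identifies $\Delta_d$ with restriction to the Borel--Serre faces of type $P$, followed by integration over their nilmanifold fibres.
\end{proposition}

\begin{proof}
Fix a neat compact open subgroup $K\subset G_f$. The bordification $\overline X$ of \cite{BS} has a face $e(P)=\overline X_L\times N(\R)$. The homology of $(\overline X,\partial\overline X)$ is $\St(V)$, in degree $n-1$, and that of $(e(P),\partial e(P))$ is $\St(V_0)\otimes\St(V/V_0)$, in degree $n-2$. The boundary map between them retains the chambers of the building which contain $V_0$. This is Reeder's map \cite{Reeder}, which is $\Delta_{V_0}$ by \cite[Lemma 3.4]{KMP}. So on $K$-invariants, $\Delta_d$ is the boundary map from the relative homology of $\overline Y/K$ to that of its faces of type $P$, followed by pushforward along the nilmanifold bundle
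\[P(\Q)\backslash(e(P)\times G_f/K)\longrightarrow L(\Q)\backslash(\overline X_L\times N_f\backslash G_f/K).\]
Poincar\'e--Lefschetz duality turns these two maps into restriction and fibre integration. It also turns transfer into pullback, so we may take the colimit over $K$.
\end{proof}

\subsection{Cuspidal supports}
A local or global cuspidal representation $\pi_0\otimes|\det|^{h-(n+1)/2}$ of some $\GL_k$, with $\pi_0$ unitary and $h$ real, is said to have \emph{height} $h$. Put $\nu_i=|\cdot|^{i-(n+1)/2}$ and $\Sigma_k=\{\nu_1,\dots,\nu_k\}$, so that the trivial representation of $G$ has cuspidal support $\Sigma_n$. When we pass from the two factors of $L$ to $G$, the twist by $\delta^{1/2}$ raises heights on the first factor by $n-d$ and preserves those on the second.

A global cuspidal support $\phi$ has a supercuspidal support $\phi_p$ at each prime, and is determined by almost all of these \cite{JS}. We call an admissible representation $\Pi$ of $G_f$ or $G'$ \emph{automorphic} if $\Pi=\bigoplus_\phi\Pi_\phi$, where all $G_p$-constituents of $\Pi_\phi$ have support $\phi_p$. This is a decomposition into generalised eigenspaces for the Bernstein centres. Hence automorphic representations are closed under subquotients and extensions, and $\Pi\mapsto\Pi_\phi$ is exact.

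Let $\cA(G)$ be the space of automorphic forms. Given a standard parabolic $P'=L'N'$, possibly $G$, and an exponent $\mu$ whose real part is strictly dominant for $P'$, let $c_\mu$ be the component of exponent $\mu$ of the constant term along $P'$. Put $t(\mu)=\langle\operatorname{Re}\mu,\rho^\vee\rangle$, and let $\cA_{\leq t}$ be the common kernel of the $c_\mu$ with $t(\mu)>t$. We use \cite[Theorems 14 and 18]{Franke}, the former as stated in \cite[Theorems 3.2 and 3.3]{LS}.

\begin{theorem}[Franke]\label{thm:franke}
The following hold for $G$, and likewise for its Levi subgroups.
\begin{enumerate}[(i)]
\item $H^*(Y;V_\lambda\otimes o)=H^*(\mathfrak g,O(n);\cA(G)\otimes V_\lambda\otimes o)$.
\item The maps $c_\mu$ induce an isomorphism $\cA_{\leq t}/\cA_{<t}\cong\bigoplus_{t(\mu)=t}\Ind_{P'}^G\cA^{\bar2}(L')_\mu$. Here $\cA^{\bar2}(L')$ is spanned by the Eisenstein series on $L'$, and their derivatives, attached to discrete automorphic representations of its Levi subgroups that are unitary up to a character of $L'$.
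\end{enumerate}
\end{theorem}

In particular $\bH_*(n,\lambda)$ is automorphic. Each support occurring in it is \emph{of type $\lambda$}: it has the infinitesimal character of $V_\lambda^\vee$, whose entries have heights $n+a,n-1+b,n-2,\dots,1$.

Suppose that $d\in\{1,2\}$ and that $\phi=\psi\cup\Sigma_{n-d}$ is of type $\lambda$. If $d=1$, then $b=0$ and $\psi$ is a character of height $n+a$. If $d=2$, then $\psi$ is either a pair of characters of heights $n+a$ and $n-1+b$, or a cuspidal representation of height $n+(a+b-1)/2$ attached to a newform of weight $a-b+2$. The exponents of a generic unitary representation of $\GL_2(\Q_p)$ lie in $[-\frac12,\frac12]$, and reach the endpoints only for twists of the Steinberg representation. So in all cases
\begin{equation}\label{eq:heights}
\text{the members of $\psi$ and of each $\psi_p$ have height at least $n-d+1$.}
\end{equation}
Let $J_d$ be the exact functor sending a representation of $G_2$ to the summand of its Jacquet module along $P$ on which $\GL_{n-d}(\Q_2)$ has support $\Sigma_{n-d}$.

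\begin{proposition}\label{prop:invertible}
Let $d\in\{1,2\}$ with $d<n$, and let $\phi=\psi\cup\Sigma_{n-d}$ be of type $\lambda$. Then $J_d(\Delta_d)$ is an isomorphism on $\phi$-summands.
\end{proposition}

\begin{proof}
Consider the component
\[c\colon\cA(G)_\phi\longrightarrow\Ind_P^G\cA(L)_{\psi,\Sigma_{n-d}}\]
of the constant term. Restriction to the faces of type $P$ is induced by the constant term, and the cohomology of these faces splits into contributions of the $H^q(\fn;V_\lambda)$. Scalars in $\GL_{n-d}$ act on $\Lambda^q\fn^\vee\otimes V_\lambda$ with weights at most $q$, while the support $\Sigma_{n-d}$ requires the weight $\dim N$. So the target of $c$ contributes only to $q=\dim N$, where fibre integration is an isomorphism. Conversely, by infinitesimal characters, $(\psi,\Sigma_{n-d})$ is the only distribution of $\phi$ that occurs in the target of $\Delta_d$. By Proposition \ref{prop:geometric}, $c$ therefore induces the $\phi$-summand of $\Delta_d$, and it suffices to prove that $J_d(c)$ is an isomorphism.

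The members of $\phi$ have distinct heights; list them in decreasing order. By M{\oe}glin--Waldspurger \cite{MW}, the support of a discrete representation is a segment $\{\pi,\pi|\cdot|,\dots,\pi|\cdot|^k\}$. A segment in $\phi$ consists of consecutive members of the list, so disjoint segments have different mean heights. Thus the summands in Theorem \ref{thm:franke}(ii) for $\cA(G)_\phi$ are indexed by the ways to cut the list into segments. Each is induced from the corresponding discrete representations, tensored with polynomials in their functions $\log|\det|$.

The same holds for the target of $c$, except that there must be a cut between $\psi$ and $\Sigma_{n-d}$. On such cuttings the functions $t$ for $G$ and $L$ differ by a constant. By transitivity of constant terms, $c$ is filtered and induces the projection onto these summands. Hence $c$ is surjective, and its kernel is filtered by the summands in which $\nu_{n-d}$ and $\nu_{n-d+1}$ lie in one segment. By the geometric lemma \cite{BZ}, in the Jacquet module of such a summand the factor $\GL_{n-d}$ receives an upper part of each segment. If it receives $\nu_{n-d}$ then it receives $\nu_{n-d+1}$, so $J_d(\ker c)=0$.
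\end{proof}

\section{Generic Steinberg homology}\label{sec:generic}

In this section, we prove the vanishing theorem on which the construction of motives rests.

For $V_1\subseteq V$, let $\Phi_j(V_1)\subseteq\St(V)$ be spanned by the apartment classes with at most $j$ vectors in $V_1$. Put $M_p=\Hom(V,\Q_p^2)$. Functions on $M_p$, or on its rank strata, will be locally constant, compactly supported, and $\GL_2(\Z_p)$-invariant. Let $\cS_p$ be the space of functions on $M_p$, and let $\cS'$ be the restricted tensor product of the $\cS_p$ over odd $p$.

\begin{definition}
Let $Z(V)$ be the space of functions $f\colon M_2\to\St(V)$ with $f(w)\in\Phi_0(\ker w)$ for all $w$. The \emph{generic Steinberg module} is $\St^{\mathrm{gen}}(V)\coloneqq Z(V)\otimes\cS'$.
\end{definition}

\begin{theorem}\label{thm:vanishing}
The group $H_j(\GL_n(\Q);\St^{\mathrm{gen}}(V)\otimes V_\lambda)$ vanishes for $n\geq3$ and all $j$. For $n\in\{1,2\}$, its dimension is at most that of $H_j(\GL_n(\Z);\St(V)\otimes V_\lambda)$.
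\end{theorem}

We need three lemmas. Define $\cS^d_p$ and $Z^d(V)$ as above, using only the matrices of rank $d$. Elements of $Z(V)$ vanish at $w=0$, so there is an exact sequence $0\to Z^2(V)\to Z(V)\to Z^1(V)\to0$.

\begin{lemma}\label{lem:filtration}
There is a filtration $Z^d(V)=\Phi_0\subseteq\dots\subseteq\Phi_{n-d}=\St(V)\otimes\cS^d_2$ such that the coproduct and restriction of functions induce isomorphisms
\[\Phi_j/\Phi_{j-1}\cong\bigoplus_{\dim V_0=j}\St(V_0)\otimes Z^d(V/V_0).\]
\end{lemma}

\begin{proof}
We first show that the coproduct identifies $\Phi_j(V_1)/\Phi_{j-1}(V_1)$ with the sum of the $\St(V_0)\otimes\Phi_0(V_1/V_0)$ over all $V_0\subseteq V_1$ of dimension $j$. The inverse sends $[u_1,\dots,u_j]\otimes[\bar v_1,\dots,\bar v_{n-j}]$ to $[u_1,\dots,u_j,v_1,\dots,v_{n-j}]$, for any lifts $v_i$. To see that this is well defined, apply \eqref{eq:rel} to $u_1,\dots,u_j$ and $n-j+1$ vectors outside $V_1$. The terms omitting some $u_i$ lie in $\Phi_{j-1}(V_1)$. This gives the relations of the second factor and, when two of the vectors agree modulo $V_0$, independence of the lifts. The relations of the first factor are \eqref{eq:rel} with $j+1$ vectors in $V_0$.

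Now let $\Phi_j$ consist of the functions with $f(w)\in\Phi_j(\ker w)$ for all $w$. By the above, the map out of $\Phi_j$ has kernel $\Phi_{j-1}$. Its target is spanned by elements $[u]\otimes1_C[\bar v]$, where $C$ is compact open and $w(\bar v_i)\neq0$ for all $i$ and all $w\in C$. Extend $C$ to a compact open set $\widetilde C$ of rank $d$ maps on $V$ with the same property. Then $1_{\widetilde C}[u,v]$ is a preimage.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Pi$ be an admissible representation of $G_p$, with Jacquet modules $\Pi_{k,n-k}$.
\begin{enumerate}[(i)]
\item We have $H_*(G_p;\Pi\otimes\cS_p^d)=H_*(\GL_{n-d}(\Q_p);(\Pi_{d,n-d})^{\GL_d(\Z_p)}\otimes|\det|^{d/2})$. Only the summand on which $\GL_{n-d}$ has support $\Sigma_{n-d}$ contributes.
\item There is a filtration of $\cS_p$ with quotients $\widehat\cS^d_p$ for $0\leq d\leq\min(2,n)$, such that $H_*(G_p;\Pi\otimes\widehat\cS^d_p)=0$ unless $\Pi_{n-d,d}$ has a constituent $\tau\boxtimes\pi$ with $\pi$ spherical and $\tau$ of support $\{\nu_{d-1},\dots,\nu_{n-2}\}$. For $n\leq2$, the submodule $\widehat\cS^n_p$ is isomorphic to $\C[G_p/G(\Z_p)]$.
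\end{enumerate}
\end{lemma}

\begin{proof}
The matrices of rank $d$ modulo $\GL_2(\Z_p)$ are the free $\Z_p$-submodules of $\Q_p^n$ of rank $d$. These form a single orbit, with stabiliser $(\GL_d(\Z_p)\times\GL_{n-d}(\Q_p))N(\Q_p)$, so the formula in (i) is Shapiro's lemma. An irreducible representation has no homology unless it has the support of the trivial representation, and $|\det|^{-d/2}$ has support $\Sigma_{n-d}$.

For (ii), the Fourier transform identifies $\cS_p$ with the functions on the dual of $M_p$, twisted by $|\det|^2$. Filter these by rank. The same computation applies with the blocks interchanged. The relevant character of $\GL_{n-d}$ is now $|\det|^{d/2-2}$, which has the stated support.
\end{proof}

For a $G(\Q)$-module $B$, put $\bh(B)\coloneqq H_*(G(\Q);B\otimes V_\lambda\otimes C_c^\infty(G'))$. The tensor product of a smooth representation with the regular representation is acyclic, and its coinvariants are the given representation. So there are natural spectral sequences
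\begin{align}
H_*(G_2;\bH_*(n,\lambda)\otimes\cS_2^d)&\implies\bh(\St(V)\otimes\cS^d_2),\label{eq:ss2}\\
H_*(G';\bh(B)\otimes\cS')&\implies H_*(G(\Q);B\otimes\cS'\otimes V_\lambda).\label{eq:ssodd}
\end{align}

\begin{lemma}\label{lem:supports}
Let $1\leq d\leq\min(2,n)$. Then $\bh(Z^d(V))$ is automorphic. Every support $\phi$ occurring in it is of type $\lambda$ and satisfies $\Sigma_{n-d}\subseteq\phi_2$. If $d<n$, then $\Sigma_{n-d}\not\subseteq\phi$.
\end{lemma}

\begin{proof}
By \eqref{eq:ss2} and Lemma \ref{lem:local}(i), all but the last assertion hold for $\bh(\St(V)\otimes\cS_2^d)$, even for $d=0$. This settles the case $n=d$, and we proceed by induction on $n$.

We compute $\bh(\Phi_j/\Phi_{j-1})$ for $j\geq1$ by Shapiro's lemma. Let $N_j$ be the unipotent radical of the stabiliser of $V_0$, with Lie algebra $\fn_j$. As $N_j(\Q)$ is dense in $N_j'\subset G'$, its homology with coefficients in $V_\lambda\otimes C_c^\infty(G')$ is $H_*(\fn_j;V_\lambda)\otimes C_c^\infty(G')_{N_j'}$. The scalar $2\in\GL(V_0)$ is central in the Levi factor. It acts with locally finite order on $C_c^\infty(G')_{N_j'}$, since it is a unit at all odd primes. On $H_*(\fn_j;V_\lambda)$ its eigenvalues are powers of $2$, and the eigenspace for $1$ is $(V/V_0)_\lambda$, in degree zero. Only this eigenspace contributes, so
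\begin{equation}\label{eq:pieces}
\bh(\Phi_j/\Phi_{j-1})=\Ind\big(\delta^{1/2}\otimes\bh(Z^d(V/V_0))\boxtimes\bh_0(\St(V_0))\big),
\end{equation}
where the subscript means that $\lambda=0$. At the prime $2$, the supports in the second factor equal $\Sigma_j$, and by induction those in the first contain $\nu_{j+1},\dots,\nu_{n-d}$. The long exact sequences of the filtration now give all but the last assertion.

Suppose that $\phi=\psi\cup\Sigma_{n-d}$ is of type $\lambda$. By \eqref{eq:heights}, in the $\phi$-summand of \eqref{eq:pieces} the second factor has global support $\Sigma_j$. The support of the first factor then contains $\nu_{j+1},\dots,\nu_{n-d}$, so by induction this summand vanishes for $0<j<n-d$. It remains to prove that
\[\bh(\St(V)\otimes\cS^d_2)_\phi\longrightarrow\bh(\Phi_{n-d}/\Phi_{n-d-1})_\phi\]
is an isomorphism. Write the $\phi$-summand of the target of $\Delta_d$ as $\Ind_{P(\Q_2)}^{G_2}\sigma$, and compare \eqref{eq:ss2} with its analogue for $L$. By Lemma \ref{lem:local}(i), the map of $E^2$-pages is induced by
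\[J_d(\bH_*(n,\lambda)_\phi)\xrightarrow{J_d(\Delta_d)}J_d(\Ind\sigma)\longrightarrow\sigma,\]
where the second map is evaluation at the identity. The first map is an isomorphism by Proposition \ref{prop:invertible}. So is the second: every other term in the geometric lemma assigns a member of $\psi_2$ to $\GL_{n-d}$, and is excluded by \eqref{eq:heights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We first show that $Z^d(V)\otimes\cS'\otimes V_\lambda$ has no homology if $d<n$. Otherwise, by \eqref{eq:ssodd}, there is a $\phi$ such that $H_*(G_p;\bh(Z^d(V))_\phi\otimes\cS_p)\neq0$ for every odd $p$. By Lemma \ref{lem:local}(ii), we have $\Sigma_{n-2}\subseteq\phi_p$ for all odd $p$.

Let $\omega$ be the central character of $\phi$ divided by $\nu_1\cdots\nu_{n-2}$. A support of rank two is the twist of its dual by its central character. Hence
\[\phi\cup\omega\Sigma_{n-2}^\vee=\omega\phi^\vee\cup\Sigma_{n-2}\]
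holds at all odd primes, and thus globally. The members of $\omega\Sigma_{n-2}^\vee$ have height at least $n+1$, so $\phi=\psi\cup\Sigma_{n-2}$. For $d=2$ this contradicts Lemma \ref{lem:supports}.

For $d=1$, that lemma says that $\nu_{n-1}$ lies in $\psi_2$ but not in $\psi$. By \eqref{eq:heights}, only $\widehat\cS_p^2$ can contribute in Lemma \ref{lem:local}(ii), so $\psi$ is unramified at all odd primes. If $\psi$ consists of characters, one of them is $\nu_{n-1}$ times a nontrivial Dirichlet character of conductor one, which is absurd. If $\psi$ is cuspidal, then $a=b=0$ and its component at $2$ is an unramified twist of the Steinberg representation. It thus comes from a newform of weight $2$ and level $2$, and there is none.

This proves the theorem for $n\geq3$. For $n\leq2$, it lets us replace $Z(V)$ by $Z^n(V)=\St(V)\otimes\C[G_2/G(\Z_2)]$. For a finite set $T$ of odd primes, define $\cS'_T$ like $\cS'$, but with the factor $\C[G_p/G(\Z_p)]$ for $p\notin T$. Sending the identity coset to the indicator function of the integral matrices exhibits $\cS'$ as the colimit of the $\cS'_T$. All local supports in $\bH_*(n,\lambda)$ have heights at least $1$. So by Lemma \ref{lem:local}(ii), the homology formed with $\cS'_T$ is unchanged if we replace $\cS_p$ by $\widehat\cS_p^n$ for $p\in T$. As $G_f=G(\Q)G(\widehat\Z)$, it is therefore $H_*(\GL_n(\Z);\St(V)\otimes V_\lambda)$. The resulting bound on dimensions passes to the colimit.
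\end{proof}

\section{An algebra of elliptic arrangements}\label{sec:algebra}

In this section, we construct a commutative algebra $\cN$ whose cohomology is computed by Theorem \ref{thm:vanishing} and whose modules give motives over $\cM_{1,1}$. From now on coefficients are rational, and tensor products and colimits are derived.

\subsection{Motivic local systems}
We use the following foundations. The derived categories of Nori motives over varieties over $\Q$ carry the six operations, and their lisse objects form tannakian categories \cite{IM,Terenzi}. There are symmetric monoidal functors of $\infty$-categories from Voevodsky motives to these, and from these to mixed Hodge modules, which commute with the six operations \cite{Tubach}. On the stack $\cM_{1,1}$ we use equivariant objects on $Y(3)$. The fibre at $\partial/\partial q$ is Ayoub's monoidal nearby motive functor \cite{Ayoub}. It is built from the six operations, so it commutes with these realisations.

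Consider the stable symmetric monoidal $\infty$-category of triples consisting of a bounded complex of Nori motives on $\cM_{1,1/\Q}$ with lisse cohomology, a Voevodsky Artin--Tate motive over $\Q$, and an identification of its realisation with the fibre at $\partial/\partial q$. Artin--Tate motives over $\Q$ have a motivic $t$-structure \cite{DG}, so this category has a bounded $t$-structure defined componentwise. Let $\cT$ be its ind-completion. On objects of $\cT$ that are bounded below, equivalences and the vanishing of cohomology can be tested on a Betti fibre.

The object $\HH$ and the torsion points of $E$ define a $t$-exact symmetric monoidal functor
\[\iota\colon\cT_0\coloneqq D\big(\mathrm{Rep}(\GL_2\times\GL_2(\widehat\Z))\big)\longrightarrow\cT.\]
The tannakian group of the heart of $\cT$ surjects onto each of the two factors, and hence onto their product. So on hearts $\iota$ is fully faithful, with image closed under subquotients. We call the objects of this image \emph{split}.

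\begin{definition}
Let $\Lambda$ be a lattice in an $n$-dimensional rational vector space $V$, and put $A=\Hom(\Lambda,E)$. An \emph{elliptic arrangement complement} is the complement $U\subseteq A$ of finitely many divisors $\{x\mid x(v)\in D\}$, where the vectors $v\in\Lambda\setminus0$ span $V$, and each $D$ is the set of points of even order in some $E[k]$. These form a symmetric monoidal category $\cJ$ under products. A morphism from $U$ to $U'$ is an injection $\Lambda\to\Lambda'$ such that $A'\to A$ maps $U'$ into $U$.
\end{definition}

Note that $U$ contains the zero section. By the Gysin sequences, its cohomological motive over $\cM_{1,1}$ is built from Tate twists of the motives of powers of $E$ and of torsion points, so it defines a commutative algebra $C(U)$ in $\cT$. The augmentation ideal of $C(A)$ has lowest cohomology $V\otimes\HH$, in degree one. This gives a natural equivalence $C(A)\simeq\iota R$, where $R=\Sym(V\otimes\HH[-1])$. We also write $R$ for $\iota R$, regard objects of $\cT$ as $R$-modules via the zero section, and put $\cO=\one\otimes_R\one=\Sym(V\otimes\HH)$.

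Let $\cL$ be the logarithm local system on a fibre of $A$, whose stalk is the completed group ring $\widehat S=\cO^\vee$ of $\pi_1(A)$. Its continuous dual $\cL^\vee$ is the local system of polynomial functions on the universal cover. The Betti fibre of $C(U)\otimes_R\one$ is $C^*(U;\cL^\vee)$. If $j\colon U\to A$ is the inclusion, then $R^cj_*\Q$ is a sum of constant sheaves on the connected intersections $B$ of codimension $c$ of the divisors. The stalk along $B$ is the span of the apartment classes formed from the divisors containing $B$ \cite[Chapter 5]{OT}.

\subsection{Rigidity}
The algebra $C(U)$ need not come from $\cT_0$, but its underlying module does.

\begin{proposition}\label{prop:rigid}
The symmetric monoidal functor sending $U\in\cJ$ to the $R$-module $C(U)$ is obtained by applying $\iota$ to a symmetric monoidal functor sending $U$ to an $R$-module $C_0(U)$ in $\cT_0$.
\end{proposition}

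We first prove a lemma. For an $R$-module $M$ that is dualisable in $\cT$, put $Q(M)=(M^\vee\otimes_R\one)[-n]$. This is an $\cO$-comodule, and the bar construction shows that it is bounded below.

\begin{lemma}\label{lem:Q}
For each morphism from $U$ to $U'$ in $\cJ$, the object $Q(C(U'))$ lies in degrees $\leq0$. The object $Q(C(U))$ lies in degree zero and is split.
\end{lemma}

\begin{proof}
On a Betti fibre, $H^iQ(C(U'))$ is dual to $H^{n-i}(U';\cL)$, with $\cL$ pulled back from $A$. Let $B\subseteq A'$ be an intersection of codimension $c$. Its image in $A$ has some dimension $e\geq n-c$, and gives a regular sequence of length $2e$ in $\widehat S$. Thus $H^k(B;\cL)=0$ for $k<2e$. As $c+2e\geq n$, the Leray spectral sequence of $U'\subseteq A'$ gives the first claim.

For $U'=U$, it also shows that $H^n(U;\cL)$ is detected by the iterated residues at the zero-dimensional intersections. There is no cohomology above degree $n$, since the fibres of $U$ are affine. The iterated residues are maps of $R$-modules $C(U)\to C(D)(-n)[-n]$, with $D\subseteq A[k]$ for some $k$. Multiplication by $k$ is an automorphism of $R$, so $R$ acts on $C(D)$ through the augmentation. Hence $Q(C(U))$ is a quotient of a sum of the split objects $C(D)^\vee(n)\otimes\cO$.
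\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
In both $\cT_0$ and $\cT$, we have $\Map_R(M,M')=\Map(M\otimes_RM'^\vee,\one)$ if $M'$ is dualisable. When $M\otimes_RM'^\vee$ lies in degrees $\leq0$, this space is the set $\Hom(H^0(M\otimes_RM'^\vee),\one)$. So $\iota$ is fully faithful on such pairs of modules.

Let $M$ be a dualisable module such that $Q(M)$ is split, lies in degree zero, and is dual to a finitely generated $\widehat S$-module. We claim that $M$ comes from $\cT_0$, and is a finite iterated extension of modules $\rho_i[i-n]$ with $\rho_i$ split and $i\geq0$. If $Q(M)=0$ then $M=0$, as the augmentation ideal of $R$ is nilpotent. Otherwise, let $\rho^\vee$ be the socle of the comodule $Q(M)$, and choose a retraction $Q(M)\to\rho^\vee$. It defines a map $\rho[-n]\to M$, with fibre $M_1$, and an exact sequence
\[0\longrightarrow Q(M)\longrightarrow\rho^\vee\otimes\cO\longrightarrow Q(M_1)\longrightarrow0.\]
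This is dual to the first step of a minimal free resolution over the regular local ring $\widehat S$. By induction on the length of that resolution, the claim holds for $M_1$. Then $M_1\otimes_R\rho^\vee[n]$ lies in degrees $\leq0$. So the map $M_1\to\rho[-n]$ comes from $\cT_0$, and so does its cone $M$. This proves the claim.

By Lemma \ref{lem:Q} the claim applies to $C(U)$. For a morphism from $U$ to $U'$, the object $C(U)\otimes_RC(U')^\vee$ is then an iterated extension of the $\rho_i\otimes Q(C(U'))[i]$, so it lies in degrees $\leq0$. Now consider the symmetric monoidal $\infty$-category of pairs $(U,M)$, with $U\in\cJ$ and $M$ an $R$-module in $\cT$ that is equivalent to $C(U)$. Consider also its analogue with $M$ in $\cT_0$ and $\iota M$ equivalent to $C(U)$. We have shown that $\iota$ is an equivalence between the two, so $U\mapsto(U,C(U))$ lifts.
\end{proof}

\subsection{The algebra and its cohomology}
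The colimit of a symmetric monoidal functor is a commutative algebra.

\begin{definition}
Let $\cN$ be the commutative algebra in $D(\mathrm{Rep}\GL_2)$ given by the $\GL_2(\widehat\Z)$-invariants of $\colim_{U\in\cJ}C_0(U)\otimes_R\one$. We write $H^i_\cN(m,r)=(H^i(\cN)\otimes S^m\HH(r))^{\GL_2}$.
\end{definition}

The zero sections give a monoidal natural transformation $C(U)\otimes_R\one\to\one$, and hence a map of commutative algebras $\varepsilon\colon\iota\cN\to\one$ in $\cT$. This is the only step that does not take place in $\cT_0$.

\begin{proposition}\label{prop:bounds}
We have $H^0(\cN)=\Q$, and $H^i(\cN)=0$ for $i\notin\{0,1,2\}$. Moreover:
\begin{enumerate}[(i)]
\item $H^1_\cN(m,r)$ has dimension at most one. It vanishes unless $m$ is even and $r=m+1$, or $m=0$ and $r\geq3$ is odd.
\item $H^2_\cN(m,r)$ vanishes unless $m>0$ is even and $r\geq m+2$. Its dimension is at most $\dim S_{m+2}+1$ for even $r$, and at most $\dim S_{m+2}$ for odd $r$.
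\end{enumerate}
\end{proposition}

\begin{proof}
We first form the left Kan extension along the functor $U\mapsto V$ to the category of rational vector spaces and injections. Its value at $V$ is the filtered colimit over all lattices and arrangements in $V$.

Let $B$ be an intersection of codimension $c$, cut out by vectors spanning $V'\subseteq V$. Then $H^*(B;\cL^\vee)=\Sym(V'\otimes\HH)$, in degree zero, so the Leray spectral sequence computing $H^*(U;\cL^\vee)$ degenerates. The possible $B$ are indexed by torsion points of $\Hom(\Lambda\cap V',E)$, that is, by cosets in $\Hom(V',\A_f^2)$. Given $w$ in this group and a line in $V'$, the line contains a vector $v$ such that $w(v)$ has even order modulo $\widehat\Z^2$ exactly when the $2$-adic component of $w$ is nonzero on it. After taking the colimit and the invariants, the cohomology in degree $c$ is therefore
\[\bigoplus_{V'\subseteq V,\ \dim V'=c}\St^{\mathrm{gen}}(V')\otimes\Sym(V'\otimes\HH)(-c).\]
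This identification holds in $\cT_0$, and not only on Betti fibres. Indeed, for $\dim V=1$ it is the residue map, and before taking invariants the cohomology is spanned by products of classes pulled back from this case.

As a functor of $V$, the displayed sum is the left Kan extension of a representation of $\GL_c(\Q)$. We have $\Sym(V\otimes\HH)=\bigoplus_\lambda V_\lambda\otimes S^{a-b}\HH(-b)$. So the filtration by cohomological degree gives a spectral sequence in which
\[H_j(\GL_n(\Q);\St^{\mathrm{gen}}(V)\otimes V_\lambda)\quad\text{contributes to}\quad H^{n-j}_\cN(a-b,a+n).\]
Now apply Theorem \ref{thm:vanishing}. The term $n=0$ gives $H^0$. The term $n=1$ has dimension at most one, and requires $j=0$, $b=0$, and $a$ even. For $n=2$, Bieri--Eckmann duality gives the bound $\dim H^{1-j}(\GL_2(\Z);\Sym^mV\otimes\det^{b+1})$. For $j=1$, this is one if $m=0$ and $b$ is odd, and zero otherwise. For $j=0$, the Eichler--Shimura isomorphism gives $\dim S_{m+2}$, plus one if $m>0$ and $b$ are both even.
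\end{proof}

\section{The Hain--Matsumoto relations}

In this section, we show that the bounds of Proposition \ref{prop:bounds} are attained in Deligne cohomology, and deduce the results of the introduction. We use the following results from \cite{HM}; part (iii) rests on \cite{Brown}.

\begin{theorem}[Hain--Matsumoto, Brown]\label{thm:HM}\leavevmode
\begin{enumerate}[(i)]
\item $\Ext^1_\MEM(\Q,S^m\HH(r))$ is one-dimensional if $m>0$ is even and $r=m+1$, or if $m=0$ and $r\geq3$ is odd. Otherwise it vanishes. In the first case its generator, the \emph{Eisenstein class}, spans $H^1_\cD$.
\item Let $m>0$ be even and $r\geq m+2$. Then $H^2_\cD(\cM_{1,1/\R};S^m\HH(r))$ is the sum of a cuspidal part of dimension $\dim S_{m+2}$ and an Eisenstein part. The latter is zero for odd $r$. For even $r$ it is a line, spanned by the product of the Eisenstein class with any nonzero extension of $\R$ by $\R(r-m-1)$. For all other $(m,r)$ this group vanishes.
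\item Products of two Eisenstein classes span $H^2_\cD$ modulo its Eisenstein part.
\end{enumerate}
\end{theorem}

\subsection{Regulators}
The map $\varepsilon$ and the Hodge realisation give multiplicative maps $H^i_\cN(m,r)\to H^i_\cD(\cM_{1,1/\C};S^m\HH(r))$.

\begin{proposition}\label{prop:regulator}
These maps are injective after tensoring with $\R$, and the bounds of Proposition \ref{prop:bounds} are attained.
\end{proposition}

\begin{proof}
It suffices to find a class in $H^1_\cN(m,r)$ with nonzero regulator for each pair in Proposition \ref{prop:bounds}(i). By Theorem \ref{thm:HM}, the regulators of the products of these classes then span a space whose dimension is the bound in Proposition \ref{prop:bounds}(ii). We will test nonvanishing on the fibre over one complex elliptic curve.

Put $\Theta(U)=\Map_R(\one,C(U)(n)[n])$. By Lemma \ref{lem:Q} this is a vector space, the same in $\cT_0$ as in $\cT$. It contains every class in $H^n(U;\cL)(n)$ whose residue has the form $f\otimes1$ with $f\in\St^{\mathrm{gen}}(V)$. Let $\Theta(V)$ be the colimit over all lattices and arrangements in $V$. Applying $-\otimes_R\one$ gives a map
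\begin{equation}\label{eq:classes}
H_j(\GL(V);\Theta(V)\otimes\cO)(-n)\longrightarrow H^{n-j}(\cN),
\end{equation}
and its composition with $\varepsilon$ is induced by restriction to the zero section.

The real Deligne complex of $(U,\cL(n))$ consists of pairs $(\omega,\eta)$, with $\omega$ a logarithmic form in $F^0$ and $\eta$ a smooth form of one degree lower satisfying $\bar\eta=-\eta$. Cocycles satisfy $\nabla\omega=0$ and $\nabla\eta=\omega-\bar\omega$. By Lemma \ref{lem:Q}, this complex has no cohomology below degree $n$, and its $H^n$ injects into Betti cohomology. So the equivariant map to it from a submodule of $\Theta(V)[-n]$ is determined up to homotopy by residues, and we may use any representatives.

We use the Fourier description of $\cL$, as in \cite{BL,Levin}. For $n=1$ it is the smooth bundle with fibre $\C[[\alpha,\bar\alpha]]$ and connection $\nabla=d+\bar\alpha\,dz-\alpha\,d\bar z$. Here $F^0=\C[[\alpha]]$, and conjugation sends $\alpha$ to $-\bar\alpha$. The characters of the finite covers of the curve are $\chi_\gamma(z)=\exp(\bar\gamma z-\gamma\bar z)$, with $\gamma$ in the rational span of the dual lattice. For general $n$ we take products. Given a Schwartz function $f$ on $\Hom(V,\A_f^2)$ and a function $k$ of $p\in\C^n$, we write
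\[\langle k\rangle=\textstyle\sum_\gamma\widehat f(\gamma)\,k(\gamma+\alpha)\,\chi_\gamma,\]
expanded as a series in $\alpha,\bar\alpha$ whose coefficients are currents. On such expressions, $\nabla$ is multiplication by $\theta=\sum_i(\bar p_i\,dz_i-p_i\,d\bar z_i)$.

For $n\in\{1,2\}$ we take $f=\bigotimes f_p$, where $f_2$ and $\widehat f_3$ are the indicator functions of the integral matrices whose reduction has rank $n$, and $f_p$ is that of all integral matrices for $p>3$.

\smallskip\noindent\emph{The case $r=m+1$.} Let $n=1$. The form $\omega=\langle dz/p\rangle$ is a sum of Kronecker forms, with simple poles and residues proportional to $f$. Its conjugate in $\cL(1)$ is $\langle d\bar z/\bar p\rangle$, so $(\omega,\langle|p|^{-2}\rangle)$ is a cocycle representing a nonzero real multiple of $f$. At the origin, the coefficient of $(\alpha\bar\alpha)^{m/2}$ in its second entry is the value at $t=m+2$ of
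\[\sum_\gamma\widehat f(\gamma)|\gamma|^{-t}=(1-2^{t-2})(1-3^{-t})\sideset{}{'}\sum_\gamma|\gamma|^{-t},\]
where the last sum is over the nonzero points of the dual lattice. For $m=0$ the value is a limit, by Kronecker's limit formula, and the zero of the first factor cancels the simple pole of the last. So it is nonzero for all even $m\geq0$, and \eqref{eq:classes} with $j=0$ gives the required class.

\smallskip\noindent\emph{The case $m=0$ and $r=b+2$ with $b$ odd.} Let $n=2$. In the coordinates given by any basis of $\Z^2$, the function $f$ is a sum of products of functions on $\A_f^2$ that have integral zero and vanish where the $2$-adic component does. The corresponding apartment class, tensored with $f$, is represented up to a common nonzero factor by
\[\omega=\Big\langle\frac{dz_1\wedge dz_2}{p_1p_2}\Big\rangle,\qquad\eta=\frac12\Big\langle\frac1{|p_1|^2}\Big(\frac{dz_2}{p_2}+\frac{d\bar z_2}{\bar p_2}\Big)-\frac1{|p_2|^2}\Big(\frac{dz_1}{p_1}+\frac{d\bar z_1}{\bar p_1}\Big)\Big\rangle.\]
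Indeed, $\nabla\eta$ differs from $\omega-\bar\omega$ by currents supported on the deleted divisors. Such apartment classes generate $\St(V)$, so $\St(V)\otimes f$ is an $\SL_2(\Z)$-submodule of $\Theta(V)$.

The triangles and edges of the Farey tessellation form a projective resolution of $\St(V)$ over $\Q[\SL_2(\Z)]$, and a triangle generates $H_1(\SL_2(\Z);\St(V))$. Choose coordinates with $z_1+z_2+z_3=0$ corresponding to the vertices of a triangle, and put $(s_1,s_2,s_3)=(p_2,-p_1,p_1-p_2)$. The cocycles of its three edges are obtained by permuting the $z_i$ and $s_i$ cyclically. The forms $\omega$ sum to zero, because $s_1+s_2+s_3=0$. The $(1,0)$-parts of the forms $\eta$ sum to
\[\Big\langle-\frac{\sum_is_i\bar s_{i+1}\bar s_{i+2}\,dz_i}{2|s_1s_2s_3|^2}\Big\rangle=\langle k\,\theta^{1,0}\rangle,\qquad\text{where }k(p)=\frac{\bar p_1p_2-p_1\bar p_2}{2|p_1p_2(p_1-p_2)|^2},\]
and the $(0,1)$-parts likewise sum to $\langle k\,\theta^{0,1}\rangle$. So we get an equivariant chain map by sending the triangle to $(0,\pm\langle k\rangle)$. Apply \eqref{eq:classes} to the triangle and the summand $\lambda=(b,b)$ of $\cO$. Up to a nonzero factor, the regulator of the resulting class is
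\begin{equation}\label{eq:sum}
\textstyle\sum_\gamma\widehat f(\gamma)\,(\Omega^bk)(\gamma).
\end{equation}
Here we view $p$ as a real $2\times2$ matrix, and $\Omega=\det(\partial/\partial p)$ is Cayley's operator. Only invertible $\gamma$ occur. The sum converges absolutely, since $\Omega^bk=O(\min|s_i|^{-1-b}\max|s_i|^{-3-b})$.

We evaluate it by an argument of Hurwitz \cite{Hurwitz}. Up to a constant, $|s_1s_2s_3|^{-2}$ is the Laplace transform, at the Gram matrix of $p$, of the cone of quadratic forms over a Farey triangle. These cones tile the cone of positive forms, whose Laplace transform is a multiple of $|\det p|^{-3}$. So the sum of $k$ over an $\SL_2(\Z)$-orbit is a nonzero constant times $\operatorname{sgn}(\det p)(\det p)^{-2}$. Being an identity of Laplace transforms, this may be differentiated term by term. Cayley's identity $\Omega\det^t=t(t+1)\det^{t-1}$ now shows that, for odd $b$, \eqref{eq:sum} is a nonzero multiple of
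\[\sum_{\gamma\in\GL_2(\Z)\backslash\GL_2(\Q)}\widehat f(\gamma)|\det\gamma|^{-r}=(1-2^{r-1})(1-2^{r-2})(1-3^{-r})(1-3^{1-r})\zeta(r)\zeta(r-1).\]
The factor $1-3\cdot2^{r-2}+2\cdot4^{r-2}$ at the prime $2$ comes from writing $f_2$ by inclusion--exclusion over the subspaces of $\mathbb F_2^2$. As $r\geq3$, the result is nonzero.
\end{proof}

\begin{remark*}
Odd zeta values arise from similar lattice sums in the theory of modular graph functions \cite{DGV}.
\end{remark*}

\subsection{Construction of motives}
Let $\cC_0$ be the category of $\cN$-modules that are finite iterated extensions of the modules $S^m\HH(r)\otimes\cN$. Since $H^0(\cN)=\Q$ and $\cN$ has no negative cohomology, $\cC_0$ is the heart of a $t$-structure on the triangulated category it generates, as in \cite[Section 1]{DG}. In particular,
\[\Ext^1_{\cC_0}(\Q,S^m\HH(r))=H^1_\cN(m,r)\qquad\text{and}\qquad\Ext^2_{\cC_0}(\Q,S^m\HH(r))\subseteq H^2_\cN(m,r).\]
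Base change along $\varepsilon$ is an exact tensor functor from $\cC_0$ to the heart of $\cT$. So $\cC_0$ is tannakian, and its group is an extension of $\GL_2$ by a prounipotent group with Lie algebra $\fu_0$. This Lie algebra has one generator of weight $-2$, corresponding to $(m,r)=(0,1)$, and all others have weight at most $-4$. Let $\fu_1$ be the quotient by that generator, and $\cC_1\subset\cC_0$ the corresponding subcategory. By the five-term exact sequence, $H^2(\fu_1)\to H^2(\fu_0)$ is injective.

\begin{lemma}\label{lem:unramified}
The realisations of an object $M$ of $\cC_1$ form a universal mixed elliptic motive.
\end{lemma}

\begin{proof}
By the definition of $\cT$, the fibre at $\partial/\partial q$ is a mixed Tate motive over $\Q$. We must show that it is unramified at each prime $p$. Choose an odd prime $\ell\neq p$, and let $N_p$ be the logarithm of the action of inertia at $p$ on the $\ell$-adic fibre. The group $\Gamma(\ell)$ acts through a pro-$\ell$ group, the curve $Y(\ell)$ has good reduction at $p$, and $\partial/\partial q$ is defined over $\Z$. By Grothendieck's specialisation theorem, $N_p$ therefore commutes with the monodromy of $\SL_2(\Z)$.

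The subquotients $W_iM/W_{i-3}M$ are semisimple, hence unramified, so $N_p$ lies in $W_{-3}$ of the constant part of $M^\vee\otimes M$. On a constant object, $W$ agrees with the weight filtration of the fibre. So $N_p$ lowers the latter by more than two. Thus all Kummer extensions occurring as subquotients of the fibre have valuation zero at $p$, which is the definition of being unramified \cite[Section 1]{DG}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{athm:main} and \ref{athm:nori}]
Lemma \ref{lem:unramified} gives a tensor functor $\cC_1\to\MEM$, and hence a homomorphism $\fu\to\fu_1$. By Proposition \ref{prop:regulator}, the composition
\[\Ext^i_{\cC_1}(\Q,S^m\HH(r))\otimes\R\longrightarrow\Ext^i_\MEM(\Q,S^m\HH(r))\otimes\R\longrightarrow H^i_\cD(\cM_{1,1/\C};S^m\HH(r))\]
is injective for $i=1,2$. For $i=1$, the first two groups have the same dimension by Theorem \ref{thm:HM}(i). So $\fu\to\fu_1$ induces an isomorphism on $H^1$ and an injection on $H^2$. By Stallings' criterion for pronilpotent Lie algebras, it is an isomorphism. Hence $\cC_1\to\MEM$ is an equivalence, which proves Theorem \ref{athm:nori} and the injectivity of $\mathrm{reg}$.

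By Theorem \ref{thm:HM}, products of classes in $\Ext^1_\MEM$ span $H^2_\cD$, except perhaps for the Eisenstein part when $r=m+2$. In that case the Eisenstein component of a class is its residue at the cusp. For a class from $\MEM$ the residue is an extension of $\Q$ by $\Q(1)$ over $\Z$, so it vanishes. This gives the dimensions in Theorem \ref{athm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acor}]
A minimal space of relations for $\fu$ is one that maps isomorphically onto
\[H_2(\fu)=\textstyle\prod_{m,r}\Ext^2_\MEM(\Q,S^m\HH(r))^\vee\otimes S^m\HH(r).\]
Over $\R$, the relations of Hain and Matsumoto are the duals of a basis of the image of $\mathrm{reg}$: the cuspidal classes give the lifts of Pollack's relations, and the Eisenstein parts give the arithmetic relations. By Theorem \ref{athm:main}, they account for all of $H_2(\fu)$.
\end{proof}

\end{document}
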